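\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\KK{{\mathbb K}}
\def\PP{{\mathbf P}}
\def\Gm{{\mathbb G}_m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Unlikely intersections in tori in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masser has conjectured a characteristic $p$ analog of Maurin's theorem on the points of a curve in $\Gm^n$ that satisfy two independent multiplicative relations. We prove this conjecture for all $n$, and we determine exactly which curves have infinitely many such points. We also extend to positive characteristic the openness theorem of Bombieri, Masser and Zannier and the bounded height theorem of Habegger. The Hodge index theorem takes the place of Ax's theorem in the proofs.
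\end{abstract}

\maketitle

\section{Introduction}

A subvariety of a torus is not expected to meet an algebraic subgroup whose codimension exceeds its dimension, and the Zilber--Pink conjecture (see \cite{Zi}, \cite{BMZ2}) predicts that such intersections are rare. For $a\in\ZZ^n$ write $x^a=x_1^{a_1}\cdots x_n^{a_n}$. In characteristic zero, if an irreducible curve $C\subset\Gm^n$ lies in no proper algebraic subgroup, then only finitely many of its points satisfy
\begin{equation}\label{two}
x^a=x^b=1\quad\text{for some linearly independent }a,b\in\ZZ^n.
\end{equation}
Bombieri, Masser and Zannier \cite{BMZ1} proved this under a stronger hypothesis. The general case is due to Maurin \cite{Mau} over $\overline\QQ$, and was extended to arbitrary fields of characteristic zero in \cite{BMZ3}. For a subvariety $X$ of higher dimension there are two basic results. The complement $X^{\rm oa}$ of the anomalous subvarieties of $X$ is open \cite{BMZ2}, and the points of $X^{\rm oa}$ lying in subgroups of codimension $\dim X$ have bounded height \cite{Ha1}.

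In characteristic $p$ the statement for curves has to be changed, since every point of $\Gm^n(\overline\FF_p)$ is torsion. Masser \cite{Mas} conjectured that (\ref{two}) still has finitely many solutions on $C$, provided that $x^a$ and $x^b$ are algebraically independent over $\FF_p$ on $C$ whenever $a$ and $b$ are linearly independent. He proved this for $n=3$, and for some special families with $n$ arbitrary. Additive analogs are studied in \cite{BM}.

The results in characteristic zero depend on Ax's theorem \cite{Ax}, which implies that the maximal anomalous subvarieties of $X$ are accounted for by cosets of finitely many subtori. This fails in characteristic $p$. The surface $x_1+x_2=x_3+x_4=1$ meets each of the subtori $x_3=x_1^{p^e}$, $x_4=x_2^{p^e}$ in a curve.

We prove Masser's conjecture here, in a sharp form. We show in Theorem~\ref{main} that (\ref{two}) has infinitely many solutions on $C$ if and only if some surjective homomorphism $\Gm^n\to\Gm^2$ maps $C$ dominantly to a curve defined over $\overline\FF_p$. This also covers curves on which many monomials are constant. It therefore contains the Mordell--Lang theorem for curves in tori and groups of finite rank, for which see \cite{Hr}, \cite{Vo} and \cite{GM}. In arbitrary dimension we show that, in spite of the above example, $X^{\rm oa}$ is open and the bounded height theorem holds. We also obtain a version of Masser's conjecture for varieties of any dimension. The main point is that a degeneracy of $X$ with respect to monomials with real exponents always forces one with integer exponents (Proposition~\ref{rational}). For surfaces this holds for $p$-adic exponents as well (Proposition~\ref{pencil}), and the theorem on curves comes from comparing a real and a $p$-adic limit of the relations (\ref{two}).

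Section~\ref{sec2} treats monomial maps with real and $p$-adic exponents. The results on unlikely intersections are deduced in Section~\ref{sec3}.

\section{Monomial maps and degenerate subspaces}\label{sec2}

Throughout this section $k$ is an algebraically closed field, of arbitrary characteristic except in Proposition~\ref{padic}. We fix a torus over $k$, with character lattice $M$, and an irreducible closed subvariety $X$ of dimension $d\geq1$. The function on $X$ defined by $m\in M$ is denoted by $x^m$. Elements of $M_\RR=M\otimes\RR$ are viewed as linear forms on $N_\RR$, where $N$ is the dual lattice. A subspace of $M_\RR$ is \emph{rational} if it is spanned by elements of $M$.

We use two standard facts about an irreducible projective variety of dimension $d$, both valid in all characteristics (see \cite[\S1.6 and Theorem~2.2.15]{La}). The first is the Hodge index theorem: if $L_3,\ldots,L_d$ are nef, then the form $(L\cdot L'\cdot L_3\cdots L_d)$ has at most one positive eigenvalue. The second is Siu's criterion: if $L$ and $L'$ are nef $\QQ$-divisors and $(L^d)>d\,(L^{d-1}\cdot L')$, then $L-L'$ is big.

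\subsection{The degrees $D(u)$}

For $u=(u_1,\ldots,u_d)\in M^d$, let $D(u)$ be the degree of $(x^{u_1},\ldots,x^{u_d})\colon X\to\Gm^d$ if this map is dominant, and $0$ otherwise. We extend $D$ to $M_\QQ^d$ by the rule $D(ju)=j^dD(u)$ for $j>0$.

Given finitely many $m\in M$, we can choose a normal projective model of $X$ on which each $x^m$ is a morphism to $\PP^1$. Let $L_m$ be the pull-back of $\mathcal O(1)$, and put $L_{m/j}=\frac1jL_m$ for $j>0$. These classes are nef, and
\begin{equation}\label{int}
D(u)=(L_{u_1}\cdots L_{u_d}).
\end{equation}

There is a second formula for $D$. The tropicalization of $X$ is the support of a rational fan in $N_\RR$. Its maximal cones form a finite set $\Sigma$, have dimension $d$, and carry positive integer weights $m_\sigma$. We view $u\in M_\RR^d$ as a linear map $N_\RR\to\RR^d$, and write $\det_\sigma(u)$ for its determinant on a fixed basis of $N\cap\RR\sigma$. The formula of Sturmfels and Tevelev \cite{ST} (see \cite[Theorem~13.17]{Gu} for arbitrary fields) says that for $u\in M_\QQ^d$ and $y\in\RR^d$ outside finitely many hyperplanes,
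\begin{equation}\label{ST}
D(u)=\sum_{\sigma\in\Sigma,\ y\in u(\sigma)}m_\sigma\,|{\det}_\sigma(u)|.
\end{equation}
It was applied to unlikely intersections in characteristic zero in \cite{Ha2}.

For $u\in M_\RR^d$, we call $y$ \emph{regular} for $u$ if it is not on the boundary of $u(\sigma)$ for any $\sigma$ with $\det_\sigma(u)\neq0$. Almost every $y$ is regular.

\begin{lemma}\label{cont}
The function $D$ extends continuously to $M_\RR^d$, and (\ref{ST}) holds whenever $y$ is regular for $u$. In particular, $D(u)>0$ if and only if $\det_\sigma(u)\neq0$ for some $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
The right side of (\ref{ST}) is continuous at $(u,y)$ if $y$ is regular for $u$. Indeed, when $\det_\sigma(u)\neq0$ the condition $y\in u(\sigma)$ is unaffected by small perturbations, and the other terms tend to $0$. For any rational sequence $u^{(j)}\to u$ we can choose $y^{(j)}\to y$ such that (\ref{ST}) holds for each pair $(u^{(j)},y^{(j)})$. Hence $D(u^{(j)})$ converges to the right side of (\ref{ST}), and the assertions follow.
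\end{proof}

\begin{lemma}\label{hodge}
Let $d\geq2$, fix $u_3,\ldots,u_d\in M_\RR$, and put $q(a,b)=D(a,b,u_3,\ldots,u_d)$. If $a,a'\in M_\RR$ satisfy $q(a,a')=0$, then
\[
q(a,b)\,q(a',b')=q(a,b')\,q(a',b)\quad\text{for all }b,b'\in M_\RR.
\]
\end{lemma}

\begin{proof}
Consider the symmetric $4\times4$ matrix of values of $q$ on any four vectors. If all the data are rational, it has at most one positive eigenvalue, by (\ref{int}) and the Hodge index theorem. By continuity the same holds for real data. For the vectors $a,a',b,b'$ the upper left $2\times2$ block is zero. If the upper right block were invertible, the matrix would be nonsingular with a two-dimensional isotropic subspace, hence of signature $(2,2)$.
\end{proof}

\subsection{Real and rational subspaces}

\begin{definition}
For a subspace $W\subseteq M_\RR$, let $W|_\sigma$ be the space of restrictions of its elements to $\RR\sigma$. We put $\rho(W)=\max_{\sigma\in\Sigma}\dim W|_\sigma$.
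\end{definition}

Algebraically independent monomials on $X$ can be completed to a transcendence basis consisting of monomials. It follows from Lemma~\ref{cont} that for rational $W$, the number $\rho(W)$ is the transcendence degree over $k$ of the field generated by the $x^m$ with $m\in W\cap M$.

\begin{proposition}\label{rational}
Let $V\subseteq M_\RR$ be a rational subspace. For every subspace $W\subseteq V$ there is a rational subspace $W'\subseteq V$ with $\dim W'=\dim W$ and $\rho(W')\leq\rho(W)$.
\end{proposition}

In characteristic zero, statements of this kind are obtained from Ax's theorem (see \cite{Ha1}, \cite{Re}). We deduce the proposition from the next lemma.

\begin{lemma}\label{kernel}
Let $0<s<d$, and let $W$ be maximal among the subspaces of $V$ with $\rho(W)=s$. If $\sigma\in\Sigma$ and $\dim W|_\sigma=s$, then $W\cap\sigma^\perp$ is rational.
\end{lemma}

\begin{proof}
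Call $\tau\in\Sigma$ \emph{good} if $\dim W|_\tau=s$. Let $\Sigma_0$ be the set of good cones with $W\cap\tau^\perp=W\cap\sigma^\perp$, and let $\Sigma_1$ be the set of the other good cones. The space
\[
V_0=V\cap\bigcap_{\tau\in\Sigma_0}\tau^\perp
\]
is rational, and $W\cap\sigma^\perp\subseteq V_0\subseteq\sigma^\perp$. It is therefore enough to show that $V_0\subseteq W$.

For $\tau\in\Sigma_1$, the space $W\cap\tau^\perp$ has the same dimension as $W\cap\sigma^\perp$, so it does not vanish on $\sigma$. Choose $w$ in the relative interior of $\sigma$ at which neither $W$ nor any of these spaces vanishes, and put $W_0=W\cap w^\perp$. Then $\dim W_0|_\sigma=s-1$, while $W_0|_\tau=W|_\tau$ for $\tau\in\Sigma_1$. Thus for general $u_1,\ldots,u_s\in W_0$ we have:
\begin{enumerate}
\item[(a)] $u_1,\ldots,u_s$ give a basis of $W|_\tau$ for every $\tau\in\Sigma_1$;
\item[(b)] $u_2,\ldots,u_s$ are linearly independent on $\RR\sigma$.
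\end{enumerate}
Choose also $v\in W$ with $v(w)=1$. For $z\in M_\RR^{d-s}$ and $t\in\RR$, set
\[
\phi_t=(u_1+tv,u_2,\ldots,u_s,z)\quad\text{and}\quad f_z(t)=D(\phi_t).
\]

We show first that
\begin{equation}\label{prop}
f_z(t)f_{z'}(1)=f_{z'}(t)f_z(1)\quad\text{for all }z,z',t.
\end{equation}
Since $\rho(W)=s$, the function $D$ vanishes on every tuple with $s+1$ entries in $W$. Lemma~\ref{hodge}, applied to $a=u_1+tv$ and $a'=u_1+v$, gives (\ref{prop}) when $z$ and $z'$ differ in one entry. The forms $u_1+v,u_2,\ldots,u_s$ are independent on $\RR\sigma$, so $f_z(1)>0$ for $z$ in a nonempty Zariski open set. For a general pair $(z,z')$ we can pass from $z$ to $z'$ inside this set by changing one entry at a time. This proves (\ref{prop}) for a dense set of pairs, hence for all pairs.

Next we compute $\Delta_z(t)=f_z(t)+f_z(-t)-2f_z(0)$ for $t=1/j$ with $j\gg0$. Fix $z$, and put $\delta_\tau(t)=\det_\tau(\phi_t)$, an affine function of $t$. Choose $y$ regular for $\phi_0$ and for all $\phi_{\pm1/j}$. If $\delta_\tau(0)\neq0$, the contribution of $\tau$ to (\ref{ST}) is affine in $t$ near $0$. Therefore
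\begin{equation}\label{kink}
\Delta_z(t)=\sum_{\tau\,:\,\delta_\tau(0)=0}n_\tau(t)\,m_\tau\,|\delta_\tau(t)|,
\end{equation}
where $n_\tau(t)\in\{0,1,2\}$ is the number of signs for which $y\in\phi_{\pm t}(\tau)$.

By (b), there is a tuple $z^0$ with entries in $w^\perp$ such that the $d-1$ forms $u_2,\ldots,u_s,z^0$ are independent on $\RR\sigma$. For $z=z^0$ we have $\delta_\sigma(t)=0$ if and only if $t=0$. In particular $f_{z^0}(1)>0$, and we may take $y\notin\phi_0(\RR\sigma)$. Let $w'\in\RR\sigma$ be the point at which these $d-1$ forms take the values $y_2,\ldots,y_d$ and $v$ vanishes. Then $c=y_1-u_1(w')$ is nonzero, and
\[
\phi_t\Big(w'+\frac ct\,w\Big)=y\quad\text{for }t\neq0.
\]
When $c/t$ is large and positive, the point $w'+(c/t)w$ lies in $\sigma$. Hence (\ref{kink}) gives $\Delta_{z^0}(1/j)>0$ for $j\gg0$.

Suppose now that there is $m\in V_0\smallsetminus W$. By maximality, $W+\RR m$ restricts to a space of dimension $s+1$ on some cone. This cone is good and $m$ does not vanish on it, so it belongs to $\Sigma_1$. By (a), we can find $z=(m,z_2,\ldots,z_{d-s})$ with $f_z(0)>0$. By (\ref{prop}), $f_z$ is then a positive multiple of $f_{z^0}$, so $\Delta_z(1/j)>0$ for $j\gg0$. For this $z$, formula (\ref{kink}) provides a cone $\tau$ such that $\delta_\tau(0)=0$ but $\delta_\tau$ is not identically zero. The second condition shows that $\tau$ is good and that $z$ gives a basis of $(\RR\tau)^*/(W|_\tau)$. In particular $m$ does not vanish on $\tau$, so $\tau\in\Sigma_1$. But then (a) gives $\delta_\tau(0)\neq0$, a contradiction.
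\end{proof}

\begin{proof}[Proof of Proposition~\ref{rational}]
We use induction on $s=\rho(W)$. If $s=d$ there is nothing to prove. If $s=0$, then $W$ lies in the rational space $V\cap\bigcap_{\sigma}\sigma^\perp$, and we take $W'$ in this space. Let $0<s<d$. Since $\rho$ is monotone, we may enlarge $W$ and assume that it is maximal as in Lemma~\ref{kernel}. The sum of the spaces $W\cap\sigma^\perp$, over the cones with $\dim W|_\sigma=s$, is then rational. If this sum is $W$, we are done. Otherwise it is contained in a hyperplane $W_1$ of $W$, and $\rho(W_1)\leq s-1$. By induction there is a rational $W_1'\subset V$ with $\dim W_1'=\dim W-1$ and $\rho(W_1')\leq s-1$. We obtain $W'$ by adding a rational line of $V$ not contained in $W_1'$.
\end{proof}

\subsection{Degenerate planes on a surface}\label{surf}

In this subsection $d=2$ and $F=k(X)$. We fix a subgroup $A\subseteq M$ such that $x^a$ is nonconstant for every nonzero $a\in A$. Let $\KK$ be a field of characteristic zero.

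\begin{definition}
A plane $W\subseteq A\otimes\KK$ is \emph{nondegenerate} if there is a valuation $\nu$ of $F/k$ with value group $\ZZ^2$ such that the induced map $A\otimes\KK\to\KK^2$ is injective on $W$. Otherwise $W$ is \emph{degenerate}.
\end{definition}

\begin{remark}\label{positive}
If $u_1,u_2$ span a nondegenerate plane of $A\otimes\RR$, then $D(u_1,u_2)>0$. Indeed, the inequality $D(u_1,u_2)\geq|\det(\nu(u_1),\nu(u_2))|$ holds on $A^2$, because the degree of a field extension is at least the ramification index. It extends to real vectors by homogeneity and continuity.
\end{remark}

The following argument is modeled on the ways of producing a pencil in \cite{LY} and \cite{To}.

\begin{proposition}\label{pencil}
If $W\subseteq A\otimes\KK$ is a degenerate plane, then $W\subseteq A_1\otimes\KK$ for a subgroup $A_1\subseteq A$ such that $x^a$ and $x^b$ are algebraically dependent over $k$ for all $a,b\in A_1$.
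\end{proposition}

\begin{proof}
Choose a smooth projective model $S$ of $F$ on which the divisors of all $x^a$, $a\in A$, are supported on a simple normal crossing divisor $\sum E_i$. Let $\ell_i\in W^*$ be the form given by $\ord_{E_i}$. The $\ell_i$ span $W^*$, since $\dv$ is injective on $A\otimes\KK$. At a point of $E_i\cap E_j$ there is a valuation with value group $\ZZ^2$ that restricts to $(\ord_{E_i},\ord_{E_j})$ on $A$. Hence $\ell_i$ and $\ell_j$ are linearly dependent whenever $E_i$ meets $E_j$.

Let $Z_1,\ldots,Z_r$ be the connected components of the union of the $E_i$ with $\ell_i\neq0$. The forms belonging to one component span a line, so $r\geq2$. For $w\in W$, the divisor $\dv(w)$ is numerically trivial and is supported on $\bigcup Z_\alpha$. Its part on $Z_\alpha$ therefore lies in the kernel of the intersection matrix $Q_\alpha$ of $Z_\alpha$. In particular, each integer matrix $Q_\alpha$ is singular.

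If $Q_\alpha$ is negative semidefinite, then its kernel is spanned by an effective divisor $G_\alpha$ with support $Z_\alpha$. To see this, note that replacing the coefficients of a real divisor by their absolute values does not decrease its self-intersection, and so preserves the kernel. By connectedness, a nonzero effective divisor in the kernel has full support. Thus no nonzero element of the kernel has a zero coefficient, and the kernel is a line.

We claim that every $Q_\beta$ is negative semidefinite. Otherwise $Z_\beta$ supports a divisor of positive self-intersection. Take $\alpha\neq\beta$. By the Hodge index theorem on $S$, the matrix $Q_\alpha$ is negative semidefinite and $G_\alpha$ is numerically trivial. This is impossible for a nonzero effective divisor.

Let $A_1$ consist of the $a\in A$ with $\dv(x^a)\in\sum\QQ G_\alpha$. Since $\dv(W)\subseteq\sum\KK G_\alpha$, we have $W\subseteq A_1\otimes\KK$. For $a\in A_1$, the zeros and poles of $x^a$ are disjoint. Thus for $a,b\in A_1$ we get a morphism $(x^a,x^b)\colon S\to\PP^1\times\PP^1$. It has degree zero, because $(G_\alpha\cdot G_\beta)=0$ for all $\alpha$ and $\beta$.
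\end{proof}

\subsection{Perturbing the exponents}

We say that a subset $R\subseteq M_\QQ$ \emph{contracts} an irreducible subvariety of $X$ if $x^m$ is constant on it for every $m\in M\cap\QQ R$. We show that exponents close to nondegenerate ones can only contract curves inside a fixed proper closed subset. The real case is Habegger's argument from \cite{Ha1}.

On the algebraic closure of $k_0(t)$, with $k_0$ algebraically closed, we write $h$ for the absolute height. Thus $h(\xi)=\sum_v|\ord_v\xi|/(2[L:k_0(t)])$, where $v$ runs over the places of any finite extension $L$ of $k_0(t)$ containing $\xi\neq0$. Fix a basis $e_j$ of $M$, and let $\|\cdot\|$ be the corresponding maximum norm. If $k=\overline{\FF_p(t)}$ and $P\in X(k)$, put $h(P)=\sum_jh(x^{e_j}(P))$.

\begin{proposition}\label{real}
Let $u\in M_\RR^d$ satisfy $D(u)>0$. There are a neighborhood $\mathcal U$ of $u$ and a dense open subset $U\subseteq X$ with the following properties.
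\begin{enumerate}
\item[(1)] No $v\in\mathcal U\cap M_\QQ^d$ contracts a curve that meets $U$.
\item[(2)] If $k=\overline{\FF_p(t)}$, then $h$ is bounded on the set of $P\in U(k)$ for which there are $v\in\mathcal U\cap M_\QQ^d$ and $j>0$ with $jv\in M^d$ and $x^{jv_i}(P)=1$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u'\in M_\QQ^d$, put $L=\sum_iL_{u_i'}$ and $H=\sum_jL_{e_j}$. By (\ref{int}) and Lemma~\ref{cont}, the numbers $(L^d)=d!\,D(u')$ and $(L^{d-1}\cdot H)$ extend to continuous functions of $u'$. Siu's criterion gives a rational $\delta>0$ such that $L-2\delta H$ is big for all $u'$ near $u$. Let
\[
\mathcal U=\Big\{v\in M_\RR^d\ \Big|\ \sum_i\|v_i-u_i\|<\delta/2\Big\},
\]
and fix one such $u'$ in $\mathcal U$. A positive multiple of $L-2\delta H$ is linearly equivalent to an effective divisor on a model of $X$. Take for $U$ a dense open subset of both $X$ and this model that misses the divisor.

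For a curve $C$ meeting $U$, the degree of $x^m$ on $C$ extends to a seminorm $\deg_C$ on $M_\RR$, and $\deg_C(m)\leq\|m\|\,(H\cdot C)$. For $v\in\mathcal U$ we get
\[
\sum_i\deg_C(v_i)\geq(L\cdot C)-\delta\,(H\cdot C)\geq\delta\,(H\cdot C)>0,
\]
which proves (1). Likewise, $h(x^m(P))$ extends to a seminorm $h_P$ with $h_P(m)\leq\|m\|\,h(P)$. The height attached to an effective divisor is bounded below off its support, so $\sum_ih_P(u_i')\geq2\delta h(P)-c$ on $U$ for a constant $c$. Hence $\sum_ih_P(v_i)\geq\delta h(P)-c$ for all $v\in\mathcal U$, which proves (2).
\end{proof}

\begin{proposition}\label{padic}
Keep the notation of \S\ref{surf}, and suppose that $k$ has characteristic $p>0$. Let $W\subseteq A\otimes\ZZ_p$ be a submodule of rank two spanning a nondegenerate plane over $\QQ_p$. There are an integer $e$ and a dense open subset $U\subseteq X$ such that no subgroup $R\subseteq A$ having the same image as $W$ in $A/p^{e+1}A$ contracts a curve that meets $U$.
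\end{proposition}

\begin{proof}
Let $\nu$ be a valuation such that $\nu(W)$ has finite index $c$ in $\ZZ_p^2$. Let $F_e$ be the field generated over $F^{p^e}$ by the $x^a$ with $a\in A$ congruent to an element of $W$ modulo $p^e$. These fields form a decreasing sequence. We have $[F:F^{p^e}]=p^{2e}$, and comparing value groups gives $[F_e:F^{p^e}]\geq p^{2e}/c$. Thus $[F:F_e]\leq c$, and we can fix $e$ with $F_e=F_{e+1}$.

Let $a,b\in A$ generate the image of $W$ in $A/p^{e+1}A$. Then
\[
F_e=F^{p^{e+1}}(x^a,x^b)=F_e^p(x^a,x^b),
\]
so $\omega=\dlog x^a\wedge\dlog x^b$ is nonzero in $\Omega^2_{F_e/k}$. Choose a smooth affine model $X'$ of $F_e$ on which $x^a$, $x^b$ and the $x^{p^em}$, $m\in A$, are units, and on which $\omega$ has no zeros. The rational map $X\dashrightarrow X'$ is a quasi-finite morphism on a dense open subset $U$.

If $R$ is as in the statement, it contains elements $a'$ and $b'$ congruent to $a$ and $b$ modulo $p^{e+1}$. The functions $x^{a'-a}$ and $x^{b'-b}$ are $p$th powers of units on $X'$, so $\dlog x^{a'}\wedge\dlog x^{b'}=\omega$. Hence $(x^{a'},x^{b'})$ is \'etale on $X'$, and therefore quasi-finite on $U$.
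\end{proof}

\section{Finiteness and closedness}\label{sec3}

We now come to the two main theorems.

\begin{theorem}\label{main}
Let $k\subseteq K$ be algebraically closed fields of characteristic $p>0$, and let $C\subseteq\Gm^n$ be an irreducible curve over $K$. The following are equivalent.
\begin{enumerate}
\item[(1)] For infinitely many $P\in C(K)$ there are linearly independent $a,b\in\ZZ^n$ with $x^a(P),x^b(P)\in k$.
\item[(2)] There are linearly independent $a,b\in\ZZ^n$ such that the functions $x^a,x^b\in K(C)$ are algebraically dependent over $k$ and are not both in $K$.
\end{enumerate}
\end{theorem}

Condition (2) says that $(x^a,x^b)$ maps $C$ dominantly to a curve defined over $k$. For $k=\overline\FF_p$, the points in (1) are exactly the solutions of (\ref{two}). Masser's hypothesis excludes (2), so his conjecture follows.

\begin{theorem}\label{closed}
Let $\varphi\colon X\to\Gm^n$ be a morphism of varieties over an algebraically closed field $k$, and let $r,e\geq1$. Let $Z_{r,e}$ be the union of the irreducible closed subvarieties of $X$ of dimension at least $e$ on which $\pi\circ\varphi$ is constant for some surjective homomorphism $\pi\colon\Gm^n\to\Gm^r$. Then $Z_{r,e}$ is closed. Moreover, for each of its irreducible components $Y$ there is such a $\pi$ with $\dim\pi(\varphi(Y))\leq\dim Y-e$.
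\end{theorem}

In characteristic zero this follows from Ax's theorem, as in \cite{BMZ2} and \cite{Re}.

We need two more ingredients for Theorem~\ref{main}. The first reduces it to transcendence degree one.

\begin{lemma}\label{reduce}
Let $K$ be algebraically closed and of finite transcendence degree over an algebraically closed field $k$. There are an algebraically closed field $k'\supseteq k$ and a $k$-embedding of $K$ in $\overline{k'(t)}$ such that $K\cap k'=k$.
\end{lemma}

\begin{proof}
Let $t_1,\ldots,t_l$ be a transcendence basis of $K$. Let $k'$ be the algebraic closure of $k(\xi_1,\eta_1,\ldots,\xi_l,\eta_l)$, with the $\xi_i$ and $\eta_i$ indeterminates, and embed $K$ so that $t_i=\xi_i+\eta_it$. Let $\theta$ be a $k'$-automorphism of $\overline{k'(t)}$ with $\theta(t)=t+1$. The $2l$ elements $t_i,\theta(t_i)$ are algebraically independent over $k$. Hence $K\cap k'\subseteq K\cap\theta(K)=k$.
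\end{proof}

The second bounds the height of certain inseparable points. It uses the classical device of differentiating a multiplicative relation (compare \cite{Vo}, and \cite{Kim} for inseparable points).

Let $k$ be algebraically closed of characteristic $p$, let $K=\overline{k(t)}$, and let $K_0\subset K$ be finite over $k(t)$. Let $C$ be a smooth, geometrically integral curve over $K_0$. Suppose that $A=\Lambda\oplus\Lambda'$ is a lattice with a homomorphism $a\mapsto x^a$ to $\mathcal O(C)^*$ such that
\begin{equation}\label{sat}
\begin{aligned}
&\Lambda\text{ maps isomorphically onto a saturated subgroup of }K_0^*/k^*,\\
&\Lambda'\text{ maps isomorphically onto a saturated subgroup of }K(C)^*/K^*.
\end{aligned}
\end{equation}
Here a subgroup is called saturated if the quotient is torsion-free.

\begin{proposition}\label{height}
Let $\mathcal P$ be the set of $P\in C(K)$ for which there is a saturated subgroup $R\subseteq A$ of rank two, contained in $\Lambda\oplus p\Lambda'$, with $x^a(P)\in k$ for all $a\in R$. For every $m\in A$, the height $h(x^m(P))$ is bounded on $\mathcal P$.
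\end{proposition}

\begin{proof}
For $m\in\Lambda'$, the form $\omega_m=\dlog x^m\in\Omega_{C/K_0}$ depends only on $m$ modulo $p$, so there are finitely many such forms. By (\ref{sat}), we have $\omega_m=0$ only if $m\in p\Lambda'$. If $m,m'\in\Lambda'$ are independent modulo $p$, then $\omega_m/\omega_{m'}$ is nonconstant on $C$. Indeed, suppose that $\omega_m=c\,\omega_{m'}$ with $c\in K$. The Cartier operator of $K(C)$ fixes logarithmic forms, so $c^{1/p}=c$. Then $c\in\FF_p$ and $\omega_{m-cm'}=0$, a contradiction.

Let $P\in\mathcal P$. Discarding finitely many points, we may assume that no nonzero $\omega_m$ vanishes at $P$. Since $R\cap\Lambda=0$, the theory of elementary divisors gives a basis
\[
\alpha+p^ea,\qquad\beta+p^{e'}b
\]
of $R$, where $e,e'\geq1$, $\alpha,\beta\in\Lambda$, and $a,b\in\Lambda'$ are independent modulo $p$. As $R$ is saturated, $\alpha$ and $\beta$ are not in $p\Lambda$. By (\ref{sat}), $x^\alpha$ and $x^\beta$ are not $p$th powers in $K_0$, so each of them generates $K_0$ over $K_0^{p^j}$ for every $j$. If $L=K_0(P)$, it follows that
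\begin{equation}\label{same}
x^\alpha\in L^{p^j}\iff K_0\subseteq L^{p^j}\iff x^\beta\in L^{p^j}.
\end{equation}

Put $f=x^a(P)$ and $g=x^b(P)$, so that $x^\alpha f^{p^e}$ and $x^\beta g^{p^{e'}}$ lie in $k^*$. By (\ref{same}) we have $K_0\subseteq L^p$, so $\Omega_{L/K_0}=\Omega_{L/k}$ is one-dimensional. The surjection $\Omega_{C/K_0}\otimes L\to\Omega_{L/K_0}$ is therefore an isomorphism. It takes the values of $\omega_a$ and $\omega_b$ at $P$ to $\dlog f$ and $\dlog g$. Hence $f,g\notin L^p$, and (\ref{same}) gives $e=e'$.

Let $q=p^e$. We transport the identity $\dlog f=(\omega_a/\omega_b)(P)\dlog g$ by the Frobenius isomorphism from $L$ to $L^q\supseteq K_0$. This gives
\[
\Big(\frac{\omega_a}{\omega_b}(P)\Big)^q=\frac{\dlog x^\alpha}{\dlog x^\beta},
\]
where the right side is computed in $\Omega_{K_0/k}$. That side depends only on $\alpha$ and $\beta$ modulo $p$, so it has bounded height. Thus one of finitely many nonconstant functions on $C$ takes a value of bounded height at $P$. On a curve, the height of the value of any fixed function is bounded linearly in terms of that of a nonconstant function, and the assertion follows.
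\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A curve over $k$ has infinitely many $k$-points, so (2) implies (1). Suppose that (1) holds and (2) fails. Then $x^a\notin k$ for $a\neq0$, since otherwise $a$ and a nonconstant coordinate would satisfy (2).

In particular, at each point in (1) some nonconstant monomial takes a value in $k$. These points are therefore algebraic over any field of definition of $C$ containing $k$, and we may assume that $K$ has finite transcendence degree over $k$. Let $k'$ be as in Lemma~\ref{reduce}. A plane curve defined over both $K$ and $k'$ is defined over $k$, as one sees by normalizing a coefficient of its equation to be $1$. Hence (1) holds and (2) fails for $k'\subset\overline{k'(t)}$ as well, and we may assume that $K=\overline{k(t)}$.

We next arrange (\ref{sat}). Let $A^0\simeq\ZZ^n$ be the group generated by the coordinates in $K(C)^*/k^*$. The saturation of its image in $K(C)^*/K^*$ is finitely generated, as one sees by taking divisors. Since $K^*$ is divisible, a basis of this saturation lifts to functions each of which has a power in $A^0$. Let $\Lambda'$ be the group that they generate. Choose $K_0$ finite over $k(t)$ such that $C$ and these functions are defined over $K_0$, and let $\Lambda$ be the saturation of $A^0\cap(K^*/k^*)$ in $K_0^*/k^*$. Then $A=\Lambda\oplus\Lambda'$ contains $A^0$ with finite index. We lift $A$ to a subgroup of $F^*$, where $F=K_0(C)$. After removing finitely many points from $C$, we are in the setting of Proposition~\ref{height}.

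Choose a surface $X$ over $k$ with function field $F$, closed in a torus whose character lattice contains $A$. Any sufficiently small affine model will do. All but finitely many $P\in C(K)$ determine a curve $D_P\subset X$ with function field $K_0(P)$, and each dense open subset of $X$ meets $D_P$ for all but finitely many $P$. Since (2) fails, the group $A_1$ in Proposition~\ref{pencil} must consist of functions that are constant on $C$. Therefore
\begin{equation}\label{inLambda}
\text{every degenerate plane in }A\otimes\KK\text{ lies in }\Lambda\otimes\KK.
\end{equation}

By (1), there are distinct points $P_1,P_2,\ldots$ and saturated subgroups $R_i\subseteq A$ of rank two such that $R_i$ contracts $D_{P_i}$. By compactness, we may pass to a subsequence along which the planes $R_i\otimes\RR$ converge to a plane $W_\infty\subseteq A\otimes\RR$, and the modules $R_i\otimes\ZZ_p$ converge to a direct summand $W_p\subseteq A\otimes\ZZ_p$ of rank two. The latter means that for each $e$, the images of $R_i$ and $W_p$ in $A/p^eA$ agree for $i\gg0$.

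By Proposition~\ref{padic}, the plane spanned by $W_p$ is degenerate. Hence $W_p\subseteq\Lambda\otimes\ZZ_p$ by (\ref{inLambda}), and $R_i\subseteq\Lambda\oplus p\Lambda'$ for $i\gg0$. Let $h_i$ be the seminorm on $A\otimes\RR$ extending $h(x^m(P_i))$. By Proposition~\ref{height}, all $h_i$ are bounded above by one norm. Since $h_i$ vanishes on $R_i\otimes\RR$, we get $h_i(w)\to0$ for every $w\in W_\infty$. On the other hand, the restriction of $h_i$ to $\Lambda\otimes\RR$ is a norm that does not depend on $i$. It follows that $W_\infty\cap(\Lambda\otimes\RR)=0$, so $W_\infty$ is nondegenerate by (\ref{inLambda}).

By Remark~\ref{positive}, Proposition~\ref{real}(1) applies to a basis of $W_\infty$. For $i\gg0$ the space $R_i\otimes\QQ$ has a basis in the neighborhood $\mathcal U$, and it contracts the curve $D_{P_i}$, which meets $U$. This is a contradiction.
\end{proof}

\begin{corollary}
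Suppose that no nontrivial monomial is constant on $C$, and let $\Gamma\subseteq K^*$ be a divisible subgroup containing $k^*$ with $\Gamma/k^*$ of finite rank. There are infinitely many $P\in C(K)$ at which two independent monomials take values in $\Gamma$ if and only if some surjective homomorphism $\Gm^n\to\Gm^2$ maps $C$ into a translate, by a point of $\Gamma^2$, of a curve defined over $k$.
\end{corollary}

\begin{proof}
The condition is clearly sufficient. Conversely, let $\gamma_1,\ldots,\gamma_l$ give a $\QQ$-basis of $\Gamma/k^*$, and apply Theorem~\ref{main} to $C\times\{(\gamma_1,\ldots,\gamma_l)\}$. The exponents given by (2) have independent components in $\ZZ^n$, because a nonconstant function on $C$ and an element of $K\smallsetminus k$ are algebraically independent over $k$.
\end{proof}

We turn to varieties of higher dimension.

\begin{proof}[Proof of Theorem~\ref{closed}]
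Let $Y$ be an irreducible component of the closure of $Z_{r,e}$, and let $d=\dim Y$. Each subvariety in the definition of $Z_{r,e}$ lies in a component of this closure, so those that lie in $Y$ have dense union in $Y$. In particular $d\geq e$. It is enough to find $\pi$ with $\dim\pi(\varphi(Y))\leq d-e$, since the theorem on dimensions of fibers then gives $Y\subseteq Z_{r,e}$.

Suppose that there is no such $\pi$. Replace $Y$ by a dense open subset that is closed in a torus $\Gm^n\times\Gm^{n'}$, with $\varphi$ the first projection. We apply Section~\ref{sec2} to $Y$, with $V\subseteq M_\RR$ the span of the characters of the first factor. Put $s=d-e+1$. By assumption, $\rho(W)\geq s$ for every rational $W\subseteq V$ of dimension $r$. By Proposition~\ref{rational}, the same holds for every real $W\subseteq V$ of dimension $r$.

For each such $W$ we can thus find $u\in M_\RR^d$ with $u_1,\ldots,u_s\in W$ and $D(u)>0$. Let $\mathcal U$ and $U_W$ be given by Proposition~\ref{real}. If $W'$ is rational and close to $W$, there is a rational $v\in\mathcal U$ with $v_1,\ldots,v_s\in W'$. An integral multiple of $v$ defines a quasi-finite map $U_W\to\Gm^d$. Hence a subvariety that meets $U_W$ and is contracted by $W'\cap M$ has dimension at most $d-s=e-1$.

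The Grassmannian of $r$-planes in $V$ is compact. So the intersection of finitely many of the $U_W$ misses all subvarieties of $Y$ occurring in the definition of $Z_{r,e}$. This contradicts their density.
\end{proof}

Let $X\subseteq\Gm^n$ be irreducible and closed, of dimension $d\geq1$. An irreducible subvariety $Y\subseteq X$ of positive dimension is \emph{anomalous} if it lies in a coset of a subtorus of codimension greater than $d-\dim Y$. Recall that $X^{\rm oa}$ is the complement of the union of these subvarieties.

\begin{corollary}
Let $X$ be as above, over an algebraically closed field $k$.
\begin{enumerate}
\item[(1)] The set $X^{\rm oa}$ is open. It is nonempty if and only if every surjective homomorphism $\Gm^n\to\Gm^d$ is dominant on $X$.
\item[(2)] If $k=\overline{\FF_p(t)}$, then the points of $X^{\rm oa}$ that lie in algebraic subgroups of codimension at least $d$ have bounded height.
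\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $Y$ is anomalous, with a coset of codimension $c$. If $c<d$, we cut $Y$ by $d-c$ further monomial equations through any given point. In every case we see that each point of $Y$ lies on a curve of $X$ contained in a coset of codimension $d$. Such curves are themselves anomalous. Hence $X^{\rm oa}=X\smallsetminus Z_{d,1}$, and (1) follows from Theorem~\ref{closed}.

For (2), by Noetherian induction it is enough to bound the height of these points on a dense open subset of each irreducible closed $Y\subseteq X$ of positive dimension that meets $X^{\rm oa}$. Every surjection $\Gm^n\to\Gm^d$ is generically finite on $Y$. By Proposition~\ref{rational} for $Y$, every real subspace $W$ of dimension $d$ has $\rho(W)=\dim Y$, and so contains a tuple $u$ with $D(u)>0$. We conclude by Proposition~\ref{real}(2) and the compactness of the Grassmannian, as in the previous proof.
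\end{proof}

Our last result is the analog of Masser's conjecture in arbitrary dimension.

\begin{corollary}\label{higher}
Let $k\subseteq K$ be algebraically closed fields, and let $V\subseteq\Gm^n$ be an irreducible variety over $K$ of dimension $v<n$. Suppose that any $v+1$ monomials with linearly independent exponents are algebraically independent over $k$ in $K(V)$. Then the points of $V(K)$ at which $v+1$ such monomials take values in $k$ are not Zariski dense in $V$.
\end{corollary}

\begin{proof}
Spread $V$ out to an irreducible variety $X\subseteq\Gm^n\times B$ over $k$, where $k(B)\subseteq K$ is a field of definition of $V$, and let $b=\dim B$. Every surjection $\Gm^n\to\Gm^{v+1}$ is dominant on $X$, and $\dim X=v+b$. Thus $b\geq1$, and Theorem~\ref{closed} shows that $Z_{v+1,b}$ is a proper closed subset of $X$. A point as in the statement defines a point of the scheme $X$ over the generic point of $B$. Its closure has dimension at least $b$, and $v+1$ independent monomials are constant on it. Hence it lies in $Z_{v+1,b}$, whose inverse image in $V$ is a proper closed subset.
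\end{proof}

\begin{remark}
The hypothesis of Corollary~\ref{higher} is not necessary, as Theorem~\ref{main} shows already for $v=1$. We do not obtain a necessary and sufficient condition when $v\geq2$. To follow the proof for curves, one would first need a version of Proposition~\ref{rational} for $p$-adic subspaces, which we have proved only for planes on a surface.
\end{remark}

\end{document}
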